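# EXPONENTIAL LOWER BOUNDS ON REIDEMEISTER MOVES WITH FEW EXTRA CROSSINGS

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct diagrams of the unknot with $c$ crossings that can be untangled without ever exceeding $c$ crossings, but only by using exponentially many Reidemeister moves. Deciding whether an unknot diagram can be untangled in this way is PSPACE-complete. For links, a superpolynomial lower bound and PSPACE-hardness persist when $c^{1/2-\delta}$ extra crossings are allowed.

## 1. Introduction

Goeritz [5] discovered in 1934 that a diagram of the unknot may have to become more complicated before it can be untangled. A sequence of Reidemeister moves therefore has two costs: its length, and the size of the diagrams that it visits. We say that a sequence starting at a diagram with $c$ crossings *uses at most $k$ extra crossings* if each of its diagrams has at most $c+k$ crossings.

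Each cost has been studied separately. For the unknot, Hass and Lagarias [7] bounded the length by an exponential function of $c$, and Dynnikov [4] bounded the number of extra crossings by a quadratic one. Lackenby [12] then showed that $(236c)^{11}$ moves suffice, through diagrams with at most $(7c)^2$ crossings. He has since found a polynomial bound for each fixed link type [13]. In the other direction, Hass and Nowik [8] gave unknot diagrams that need quadratically many moves. Burton et al. [2] gave unknot diagrams that need three extra crossings, and Lunel, de Mesmay and Spreer [14] gave diagrams of split links that need on the order of $\sqrt c$. See also [1] for recent work on hard diagrams.

The short sequences in [12] are allowed many extra crossings. Can a diagram that does not need extra crossings be untangled quickly without them? We show that the answer is no, by the largest possible margin.

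**Theorem 1.1.** *There is a constant $A$ with the following property. For each $N\ge1$, there is a diagram of the unknot with at most $AN$ crossings that can be transformed into the trivial diagram using no extra crossings, and such that every sequence of Reidemeister moves that does so has length at least $2^N$.*

This is optimal apart from the value of $A$. Indeed, a shortest sequence never repeats a diagram, and the number of knot diagrams with at most $c$ crossings is at most exponential in $c$.

A diagram of the unknot is called *hard* if it cannot be untangled without extra crossings. Our second result determines the complexity of recognising such diagrams.

**Theorem 1.2.** *Deciding whether a diagram can be transformed into the trivial diagram using no extra crossings is PSPACE-complete. It remains so when the input is known to represent the unknot.*

By contrast, unknot recognition lies in NP [9], and deciding whether a diagram can be untangled in a given number of moves is NP-complete [3]. Theorem 1.2 implies that, unless NP = PSPACE, neither hardness nor its absence has certificates of polynomial size.

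For links, we can allow many extra crossings. A diagram is *minimal* if it realises the crossing number of its link.

**Theorem 1.3.** *There is a constant $A$ such that, for all $k\ge0$ and $N\ge1$, some link diagram $D$ with at most $A(k+1)^2N^2$ crossings satisfies the following.*

1. *A sequence of type III moves, followed by one type II move, takes $D$ to a minimal diagram.*
2. *Every sequence of Reidemeister moves that takes $D$ to a minimal diagram using at most $k$ extra crossings has length at least $2^N$.*

Taking $N$ to be a small power of $k$, we see that for each $\delta>0$, no polynomial bound holds for sequences with $c^{1/2-\delta}$ extra crossings. This is so even for diagrams that need no extra crossings at all. There is also a computational version.

**Theorem 1.4.** *Fix $\delta>0$. It is PSPACE-hard to distinguish link diagrams with $c$ crossings that can be reduced to $c-2$ crossings using no extra crossings from those that cannot be so reduced using $c^{1/2-\delta}$ extra crossings.*

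All four theorems hold both in the plane and on the 2-sphere. We prove the lower bounds on the sphere, where more moves are available, and the sequences that we construct lie in the plane.

These results have two limitations. They give no new lower bound when the number of crossings is unrestricted, so the optimal degree of the polynomial in [12] is not determined here. Also, for the unknot we treat only sequences with no extra crossings.

The proofs use a tangle made of two layers, one of which slides beneath the other. Each variable of a Boolean formula gives two nearly parallel strands, one in each layer. They cross once, and the position of that crossing records the value of the variable. Each clause gives three strands in the lower layer that pass over one another cyclically, so that no type III move can flip the triangle between them. This forces the clause to be satisfied. Sliding the lower layer without creating crossings then amounts to walking through the solutions of the formula.

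The computational input is a theorem of Gopalan, Kolaitis, Maneva and Papadimitriou [6]. Storing a bit as a token that travels along an edge is in the spirit of the constraint logic of Hearn and Demaine [10]. Weavings of lines were studied by Pach, Pollack and Welzl [15], and the invariant in Section 2 is a mod 2 Gauss diagram formula for Milnor's triple linking number, of the kind given by Polyak [16]. The use of a tightly linked collection of circles as an obstacle is related to [14].

The paper is organised as follows. Sections 2 and 3 contain the facts that we need about weavings and about formulae. In Section 4, we build the tangle, show how to move it, and show how to read a solution from it. In Section 5, we place it inside a diagram of the unknot and prove Theorems 1.1 and 1.2. Section 6 contains the proofs of Theorems 1.3 and 1.4. We end with some questions.

## 2. Weavings

### 2.1. Definitions

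We consider tangle diagrams in a disc, with labelled and oriented strands. A *weaving* is such a diagram in which no strand crosses itself and no two strands cross more than once. Two strands of a weaving cross exactly when their ends interleave. Each strand has two *sides*, which we name according to the arcs of the boundary circle that they contain.

Three pairwise crossing strands with given ends have two possible planar *arrangements*, which differ by a flip of the triangle between them. The order of the two crossings along any one strand determines the arrangement. The arrangement, in turn, determines on which side of each strand the other two cross, and which triples of sides have empty intersection.

Write $i/j$ for a crossing at which strand $i$ passes over strand $j$. Three strands of a weaving are *cyclic* if they can be numbered so that their crossings are $1/2$, $2/3$ and $3/1$.

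### 2.2. Cyclic triples are rigid

For distinct strands $i,j$ of any tangle diagram, let $e(i,j)$ be the number of crossings $i/j$, modulo 2. For distinct strands $1,2,3$, let $\mu(1,2,3)$ be the total number, modulo 2, of pairs of crossings of the following kinds:

1. a crossing $1/3$, and a crossing $2/3$ that comes later along strand 3;
2. a crossing $1/2$, and a crossing $2/3$ that comes later along strand 2;
3. a crossing $2/1$, and a crossing $1/3$ that comes later along strand 1.

Self-crossings play no part in these definitions.

**Lemma 2.1.** *The numbers $e(i,j)$ and $\mu(1,2,3)$ are unchanged by Reidemeister moves.*

*Proof.* A type I move has no effect. A type II move creates or removes two crossings of the same kind that are adjacent along both strands, so it changes each count by an even number.

A type III move involves three arcs, and it reverses the order of two adjacent crossings on each. It can affect the counts above only if the arcs lie on strands 1, 2 and 3, with strand 3 lowest. In that case, the first count changes by one, and so does exactly one of the other two. $\square$

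Call two tangle diagrams *similar* if their labelled ends occur in the same cyclic order and they have the same invariants $e$ and $\mu$.

**Lemma 2.2.** *Suppose that three strands form a weaving in each of two similar diagrams, and are cyclic in the first. Then they are cyclic in the second, with the same arrangement.*

*Proof.* The invariants $e$ show that the crossings are $1/2$, $2/3$ and $3/1$ in both diagrams. So only a pair of the second kind can contribute to $\mu(1,2,3)$. Hence $\mu(1,2,3)$ determines the order of the crossings along strand 2. $\square$

## 3. Walks through the solutions of a formula

### 3.1. The reachability problem

A *formula* $\varphi$ is a conjunction of clauses, each of which is a disjunction of three literals. We allow a literal to be repeated, so shorter clauses are included. We discard any clause that contains both a variable and its negation. A *solution* is a satisfying assignment. A *walk* is a sequence of solutions, each obtained from the previous one by flipping one variable.

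An *instance* consists of a formula $\varphi$, a solution $\sigma_0$ and a variable $z$. Its *length* $d$ is the least number of flips in a walk from $\sigma_0$ to a solution in which $z$ is true. If there is no such walk, then $d=\infty$. The *size* of the instance is the total number of variables and clauses.

**Proposition 3.1.** *It is PSPACE-hard to decide whether an instance has finite length.*

*Proof.* By [6], it is PSPACE-complete to decide whether two given solutions $\sigma_0,\sigma_1$ of a formula with three literals per clause are joined by a walk. Add a variable $z$, which is initially false. For each literal $\ell$ that is true in $\sigma_1$, add the clause $\neg z\vee\ell$. Then $z$ can be made true exactly when $\sigma_1$ can be reached. $\square$

### 3.2. A counter

**Proposition 3.2.** *For each $N\ge1$, there is an instance of size $O(N)$ with $3\cdot2^N\le d<\infty$.*

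*Proof.* The variables are $x_{i,j}$, for $1\le i\le N$ and $1\le j\le6$. We call $i$ the *level*. Include the clauses $\neg x_{i,j+1}\vee x_{i,j}$ for $1\le j\le5$. The variables of level $i$ are then determined by the number $n_i\in\{0,\dots,6\}$ of them that are true, and a flip changes one $n_i$ by one. For $i\ge2$, also include
$$\neg x_{i,1}\vee x_{i,2}\vee\neg x_{i-1,1},\qquad \neg x_{i,3}\vee x_{i,4}\vee x_{i-1,6},\qquad \neg x_{i,5}\vee x_{i,6}\vee\neg x_{i-1,1}.$$
These say that if $n_i$ is $1$, $3$ or $5$, then $n_{i-1}$ is $0$, $6$ or $0$ respectively. Start with every variable false, and let $z=x_{N,6}$.

Each passage of $n_i$ between $0$ and $6$ contains two disjoint passages of $n_{i-1}$. So $d\ge6\cdot2^{N-1}$.

Conversely, suppose that $n_1,\dots,n_i\in\{0,6\}$, and that $i=N$ or $n_{i+1}$ is even. We claim that $n_i$ can be moved to the opposite extreme, leaving the higher levels fixed and the lower ones in $\{0,6\}$. While $n_i$ is even, we may by induction move $n_{i-1}$ to the extreme required by the next odd value. We then change $n_i$ by two, and repeat. This proves the claim, and so $d<\infty$. $\square$

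### 3.3. The expanded formula

We will represent clauses by points and variables by lines. To make this possible, we modify the formula.

We use auxiliary symbols called *constants*. Each constant occurs once, with positive sign, and is always false. Variables and constants are together called *letters*. For each clause $\ell_1\vee\ell_2\vee\ell_3$ of $\varphi$, take new variables $y_1,y_2,y_3$ and new constants $w_1,w_2,w_3$. Replace the clause by the *main clause* $y_1\vee y_2\vee y_3$ and the three *link clauses* $\neg y_j\vee\ell_j\vee w_j$. Let $\psi$ be the resulting formula.

Each solution of $\psi$ restricts to a solution of $\varphi$. Each solution of $\varphi$ has a *standard extension* to a solution of $\psi$, in which $y_j$ has the value of $\ell_j$.

**Lemma 3.3.** *A walk for $\psi$ restricts to a walk for $\varphi$ with no more flips. The standard extensions of the two ends of a walk for $\varphi$ are joined by a walk for $\psi$.*

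*Proof.* The first statement is clear. For the second, consider one flip of a variable $x$. Every clause of $\varphi$ has a literal that is true both before and after this flip. So we may turn off the $y_j$ whose literals are about to become false, then flip $x$, and then turn on the $y_j$ whose literals have become true. $\square$

Finally, fix an integer $r\ge1$, and introduce $r$ *target clauses* $z\vee w\vee w'$, each with its own two constants. The second constant $w'$ of each is called a *trigger*. The target clauses are not part of $\psi$. From now on, a *clause* is a main, link or target clause. Each has three distinct letters.

## 4. The tangle associated with an instance

### 4.1. Lines

**Lemma 4.1.** *One can find, in polynomial time, affine coordinates $(t_x,\ell_x)$ on the plane for each letter $x$, and a point $p_K$ for each clause $K$, with the following properties. Write $\Lambda_x$ for the line $\ell_x=0$.*

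1. *No $\Lambda_x$ is vertical and no two are parallel. The lines through $p_K$ are those of the letters of $K$, and there are no other triple points.*
2. *For each clause $K$, there is a relation $\sum_{x\in K}\lambda_{K,x}\ell_x=0$, where $\lambda_{K,x}>0$ if $x$ occurs positively in $K$ and $\lambda_{K,x}<0$ if it occurs negatively.*
3. *The value $t_x(p_K)$ lies in $[-2,-1]$ if $x$ occurs positively in $K$, and in $[1,2]$ if it occurs negatively.*

*Proof.* Start with lines in general position for the variables of $\varphi$, and choose coordinates for them. For each main clause $K$, choose $p_K$ off all the lines so far. Let $x$ be the variable of $\varphi$ in the link clause of $y_j$. Take $\Lambda_{y_j}$ to be a line through $p_K$ that meets $\Lambda_x$ in the interval prescribed by (3). Their intersection is the point of the link clause. Let $t_{y_j}$ be $-1$ at $p_K$ and $1$ at that point. The three lines through $p_K$ satisfy a linear relation with non-zero coefficients. Choose the signs of the $\ell_{y_j}$ to make these coefficients positive.

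For the constant of the link clause, set $\ell_{w_j}=\ell_{y_j}-\lambda\ell_x$, where $\lambda$ has the sign with which $x$ occurs. For a target clause, choose a point of $\Lambda_z$ with $-2\le t_z\le-1$ and a line $\Lambda_w$ through it. Then set $\ell_{w'}=-\lambda\ell_z-\ell_w$, where $\lambda>0$. For each constant, let $t=-1$ at the point of its clause.

Each line is selected from a one-parameter family, and (1) excludes only polynomially many members of that family. So we may use rational parameters of polynomial size. Since each line is defined from boundedly many of these parameters, its coefficients also have polynomial size. $\square$

Now choose some further non-vertical lines, in general position subject to the stated conditions. For each clause $K$, choose two lines $u_K,v_K$ through $p_K$. For each variable $x$, choose a line $s_x$ that crosses $\Lambda_x$ at a point with $|t_x|<1$.

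Let $\Omega$ be a rectangle whose left and right sides meet all our lines. We make it large enough to contain in its interior all their intersection points, and the segment $|t_x|\le5$ of each $\Lambda_x$.

### 4.2. Strands

Each letter $x$ gives two strands
$$a_x=\{\ell_x=\varepsilon t_x\},\qquad b_x=\{\ell_x=\varepsilon(t_x+g_x(t_x))\}.$$
Here $\varepsilon>0$ is small, and $g_x$ is a piecewise linear function that we now specify. The crossings of $a_x$ and $b_x$ correspond to the zeros of $g_x$.

For $-3\le h\le3$, let $f_h$ be the function that interpolates linearly between the points $(-4,-1)$, $(h,0)$ and $(4,1)$, and is constant beyond them. Let $\chi$ be the function that is $1$ on $[-2,-1]$, vanishes outside $[-3,0]$, and is linear on the two remaining intervals. Choose $C$ so that
$$(C-3)\min|\lambda_{K,x}|>6\max|\lambda_{K,x}|.$$
Given a solution $\sigma$ of $\psi$, set
$$g_x(t)=\begin{cases} f_{-3}(t)+C\chi(t)&\text{if $x$ is a variable that is true in $\sigma$,}\\ f_{3}(t)-C\chi(-t)&\text{if $x$ is a variable that is false in $\sigma$,}\\ -1+C\chi(t)&\text{if $x$ is a trigger,}\\ -1&\text{if $x$ is any other constant.}\end{cases}$$
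We call the term involving $C$ the *bump*. Thus $a_x$ and $b_x$ cross once for a variable, twice for a trigger, and not at all for any other constant. When $\varepsilon$ is small, every other pair of strands crosses exactly once.

The strands $b_x$ form the *lower layer*. The strands $a_x,s_x,u_K,v_K$ form the *upper layer*. The crossings are chosen as follows.

- The upper layer passes over the lower layer.
- Every $u$-strand passes over every $v$-strand. Every $v$-strand passes over every $a$-strand and $s$-strand. These in turn pass over every $u$-strand.
- For each clause $K$, the three strands $b_x$ with $x\in K$ are cyclic. This is possible because two letters lie in at most one common clause.

The remaining crossings are arbitrary. After a small perturbation into general position, we obtain a tangle diagram $T(\sigma)$ in $\Omega$. Let $T$ be the diagram given by the standard extension of $\sigma_0$.

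Every strand runs monotonically from left to right, so $T$ is a braid diagram. For an instance of size $m$ and fixed $r$, it has $O(m)$ strands and $O(m^2)$ crossings. We may take $\varepsilon$ to be a rational number of polynomial size, and so $T$ can be computed in polynomial time.

For $x\in K$, the *$K$-side* of $a_x$ or $b_x$ is the side on which $\lambda_{K,x}\ell_x$ is larger. By Lemma 4.1, the point $p_K$ lies on the $K$-side of $a_x$.

The key inequality is
$$\sum_{x\in K}\lambda_{K,x}\bigl(t_x(p_K)+g_x(t_x(p_K))\bigr)>0. \tag{$*$}$$
The term for $x$ is always at least $-3|\lambda_{K,x}|$. It is at least $(C-3)|\lambda_{K,x}|$ when $x$ is a trigger or gives a true literal of $K$. So $(*)$ holds for every clause, by the choice of $C$.

Suppose that a point near $p_K$ lay in the closed $K$-sides of all three $b_x$ with $x\in K$. Adding the three resulting inequalities and using $\sum\lambda_{K,x}\ell_x=0$ would contradict $(*)$. Away from $p_K$, one of the functions $\lambda_{K,x}\ell_x$ is negative and bounded away from zero. So, for small $\varepsilon$, *the three strands have no common point, and their $K$-sides have empty intersection.*

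### 4.3. Moving the lower layer

**Proposition 4.2.** *Suppose that $d<\infty$. Then type III moves take $T$ to a diagram in which, for every trigger $x$, the two crossings of $a_x$ and $b_x$ can be removed by a type II move. Only the lower layer moves. Each $b_x$ stays close to $\Lambda_x$, and is fixed where $|t_x|\ge4$.*

*Proof.* By Lemma 3.3, there is a walk for $\psi$ that ends with $z$ true. Consider one step of this walk, in which $x$ is flipped. Lower the bump of $g_x$ to zero. Slide $h$ from one end of $[-3,3]$ to the other. Then raise the opposite bump.

Throughout this deformation, $g_x$ has exactly one zero, which is transverse. Each main or link clause has a true literal that does not involve $x$, and each target clause has its trigger. So $(*)$ continues to hold. It follows that the lower layer moves by a planar isotopy, and that its strands remain transverse to those of the upper layer. One value of $\varepsilon$ serves for all these deformations, because their slopes are uniformly bounded and $(*)$ holds with a uniform margin.

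Perturb this isotopy into general position. The diagram then changes only when a crossing of one layer passes a strand of the other. That strand is above both strands at the crossing, or below both, so each change is a type III move.

At the end of the walk, $z$ is true, and so $(*)$ holds for the target clauses without the bumps of the triggers. Deform each such bump, keeping two transverse zeros, until these zeros bound a short interval of $\Lambda_x$ that meets no other line. Again only type III moves occur. The strands $a_x,b_x$ now bound a bigonal face, with $a_x$ on top at both corners. $\square$

### 4.4. Reading a solution from a diagram

Suppose that $x\in K$, and that $u_K,v_K,b_x$ form a weaving in some diagram similar to $T$. We say that $x$ is *supported* at $K$ if the crossing of $u_K$ and $v_K$ is not on the $K$-side of $b_x$. This depends only on the arrangement of these three strands. In $T$ itself, a variable is supported at $K$ exactly when it gives a true literal of $K$.

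A *gadget* is a set of strands of one of the following three types:

1. $u_K$, $v_K$ and the three strands $b_x$ with $x\in K$;
2. $u_K,v_K,a_x,b_x$, where $x$ is a constant in $K$;
3. $u_K,v_K,u_{K'},v_{K'},a_x,b_x,s_x$, where $x$ is a variable that occurs positively in $K$ and negatively in $K'$.

**Lemma 4.3.** *Suppose that the strands of a gadget form a weaving that is similar to the tangle they form in $T$. Then, according to its type:*

1. *some letter is supported at $K$;*
2. *$x$ is not supported at $K$;*
3. *$x$ is not supported at both $K$ and $K'$.*

*Proof.* Write $p_K$ for the crossing of $u_K$ and $v_K$ in this weaving. In $T$, the triples $(u_K,v_K,a_x)$ and $(u_K,v_K,s_x)$ are cyclic. So Lemma 2.2 shows that $p_K$ lies on its original side of $a_x$ and of $s_x$, whenever these belong to the gadget. We say *above* and *below* for the sides of $a_x$ and $b_x$ on which $\ell_x$ was originally larger and smaller.

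(1) The three $b$-strands are cyclic. By Lemma 2.2, their $K$-sides still have empty intersection. Hence $p_K$ lies outside one of them.

(2) The ends of $a_x$ and $b_x$ do not interleave, so these strands are disjoint, with $b_x$ below $a_x$. The point $p_K$ is above $a_x$. It is therefore above $b_x$, which is the $K$-side.

(3) The strands $a_x,b_x$ divide the disc into four regions. Let $R_+$ be the one that is above $a_x$ and below $b_x$, and let $R_-$ be the opposite one. The region $R_+$ reaches the boundary at the end where $t_x$ is positive. If $x$ is supported at $K$, then $p_K\in R_+$. But $s_x$ separates $p_K$ from that end, so $s_x$ meets $R_+$. In the same way, if $x$ is supported at $K'$, then $s_x$ meets $R_-$.

However, $s_x$ starts below both $a_x$ and $b_x$, ends above both, and crosses each once. So it meets only one of $R_+$ and $R_-$. $\square$

Call a gadget *ordinary* if it contains no strand of a trigger. An assignment of the variables is *compatible* with a diagram if every supported occurrence of a variable is a true literal. The following is immediate from Lemma 4.3.

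**Corollary 4.4.** *Suppose that every ordinary gadget forms a weaving similar to its tangle in $T$. Then compatible assignments exist, and they are all solutions of $\psi$. If the gadgets of types 1 and 2 for some target clause also form such weavings, then $z$ is true in every compatible assignment.*

## 5. Diagrams of the unknot

### 5.1. Beads

Call a Reidemeister move *reducing* if it lowers the number of crossings.

There is a diagram of the unknot on the 2-sphere that cannot be untangled on the sphere without extra crossings [2]. Starting from such a diagram, apply type III moves and reducing moves for as long as the number of crossings can be lowered. We arrive at a non-trivial diagram $G$ of the unknot such that no sequence of type III moves makes a reducing move available. In particular, no diagram obtained from $G$ by type III moves has a monogon.

Cut $G$ open at a point of an edge. The result is a diagram of an unknotted arc in a disc, which we call a *bead*. It can be straightened inside its disc using at most $\kappa$ extra crossings, for some constant $\kappa$. In this section, we fix $r\ge\kappa/2$.

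Let $B$ be a knot diagram with finitely many marked points on its edges. Form $B^\circ$ by inserting two consecutive beads at each marked point.

**Lemma 5.1.** *Consider a sequence of Reidemeister moves that starts at $B^\circ$ and uses no extra crossings. Each move, up to and including the first reducing one, is either a type III move inside a bead, or a move of $B$ performed on a face with no marked point in its boundary.*

*Proof.* Until the first reduction, no move can increase the number of crossings. So each move is performed on a face with at most three corners. Suppose inductively that the earlier moves had the stated form. Then each bead closes up to a diagram obtained from $G$ by type III moves.

These diagrams have no monogons. So a face that runs past a marked point has at least two corners in each of the two beads there, and no move can be performed on it. Every other face is either an unmarked face of $B$ or a face inside a bead. In the latter case, the move is not reducing, by the choice of $G$. $\square$

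### 5.2. The diagram associated with an instance

Suppose that $T$ has $n$ strands, and let $\tau_1,\dots,\tau_{n-1}$ be the standard generators of the braid group. Let $B$ be the closure of the braid diagram
$$T\;T^{-1}\;\tau_1\tau_2\cdots\tau_{n-1}.$$
This is a diagram of the unknot. Mark the $2n$ ends of $T$, and mark a point on each edge of $B$ that lies outside $\Omega$. Let $D=B^\circ$.

The marked points divide $B$ into *pieces*. No piece crosses itself. No two pieces cross more than once, apart from the two strands of each trigger.

**Proposition 5.2.** *The diagram $D$ can be untangled using no extra crossings if and only if $d<\infty$. Every sequence that does so has length at least $d$.*

*Proof.* Suppose that $d<\infty$. Apply the moves of Proposition 4.2, and remove the $2r$ crossings of the triggers. We now have $2r\ge\kappa$ crossings to spare, so we can straighten the beads one at a time. Next, reverse the moves that were made in $\Omega$, which gives $B$. Finally, cancel $T$ against $T^{-1}$ by type II moves, and remove the remaining crossings by type I moves. No diagram in this sequence has more crossings than $D$.

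Conversely, consider any sequence that untangles $D$ using no extra crossings, and apply Lemma 5.1. Type III moves preserve the number of crossings between any two pieces, and create no self-crossings. Hence the first reducing move is a type II move between the two strands of a trigger.

Consider a gadget. Its strands initially form a tangle in a disc, and each move takes place on a face that contains none of their ends. So they continue to form a tangle in a disc, which changes by Reidemeister moves and isotopy. By Lemma 2.1, this tangle stays similar to the original one. If the gadget is ordinary, it remains a weaving. Thus Corollary 4.4 applies at every stage up to and including the first reduction.

The standard extension of $\sigma_0$ is compatible with $D$. A type III move changes at most one arrangement of the form $(u_K,v_K,b_x)$. So we can maintain a compatible assignment by flipping at most one variable per move. This gives a walk for $\psi$.

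After the first reduction, the two strands of one trigger are disjoint. The gadgets of its target clause are then weavings, and so $z$ is true. By Lemma 3.3, at least $d$ moves have been made. $\square$

*Proof of Theorem 1.2.* The diagram $D$ represents the unknot and can be constructed in polynomial time. So PSPACE-hardness follows from Propositions 3.1 and 5.2. For membership in PSPACE, we guess the moves one at a time and store only the current diagram, which has at most $c$ crossings. Savitch's theorem [17] makes this algorithm deterministic. $\square$

### 5.3. A construction of linear size

Applied to the counter, the construction above gives a diagram with $O(N^2)$ crossings. Most of these are between strands that have nothing to do with one another. We remove them by replacing lines with segments.

The proof of Proposition 5.2 used only the following properties of $T$ and its marked points.

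1. It is a braid diagram. No piece crosses itself, and no two pieces cross more than once, apart from the two strands of each trigger.
2. The pieces in each gadget form a tangle in some disc, and this tangle is as described in Section 4.
3. The moves of Proposition 4.2 can be performed away from the marked points.

*Proof of Theorem 1.1.* Extend the counter to an infinite formula, with a level for each integer $i$ and with $r$ target clauses for each variable $x_{i,6}$. We carry out Section 4.1 periodically, so that increasing the level by one corresponds to a horizontal translation.

To do so, choose the data for one level in the order given in Lemma 4.1, using lines that are neither horizontal nor vertical, and translate each line as soon as it is chosen. At each step, only countably many values of the parameter must be avoided. The conclusions of the lemma then hold, except that translates of the same line are parallel. No clause has two such lines. Choose the lines $u_K,v_K,s_x$ periodically too.

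Up to translation, there are finitely many gadgets. For each one, take a round disc that contains all the intersection points of its lines, and the segments $|t_x|\le5$ for its letters. Now replace each line by a segment, periodically, that extends beyond the discs of all the gadgets in which it takes part. Choose the ends of these segments generically. Define $a_x$ and $b_x$ over the segment in $\Lambda_x$ by the formulae of Section 4.2. By periodicity, one value of $\varepsilon$ serves for all levels.

Fix a translation that is longer than the horizontal extent of every segment. Join the right-hand end of each strand to the left-hand end of its image under this translation by a straight *connector*. This produces a bounded number of curves, each running monotonically from left to right. Restrict them to a horizontal interval of length $O(N)$ that contains all the strands for the instance of Proposition 3.2.

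Call those strands *active*, and choose the crossings among them as in Section 4.2. All other strands, and all connectors, are *passive*. Omit the bumps from passive strands, let the passive pieces pass over all the active ones, and choose their mutual crossings arbitrarily. Mark each point where a connector meets a strand.

The result is a braid diagram with a bounded number of strands, $O(N)$ crossings and $O(N)$ marked points. Property (1) holds because, apart from the pairs $a_x,b_x$, any two pieces are disjoint, or both straight, or close to two transverse segments. Property (2) holds by the choice of the segments.

For (3), the passive pieces may be regarded as part of the upper layer. The lower layer moves only near the segments $|t_x|\le4$ of its lines. By the generic choice of ends, it meets the passive pieces transversely there and stays away from all marked points. So the proof of Proposition 4.2 applies.

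Now form $D$ as in Section 5.2. It has $O(N)$ crossings, and Propositions 3.2 and 5.2 complete the proof. $\square$

## 6. Allowing extra crossings

### 6.1. The link diagram

We return to the tangle $T$ of Section 4, and take $r=1$. Fix $k\ge0$, and let $M=k+6$.

Replace each strand of $T$ by a *cable* of $M$ parallel copies. The two strands of the trigger are exceptions, and each is regarded as a cable with one strand. View the 2-sphere as the double of $\Omega$, and draw this cabled tangle in $\Omega$. In the other hemisphere, draw its mirror image, with the bump of the trigger omitted and with every crossing changed.

Each strand thereby closes up to a simple closed curve, which we call a *main component*. If two strands of the cabled tangle cross once, then the corresponding components cross twice and have linking number $\pm1$.

The cables divide $\partial\Omega$ into gaps. In each gap, place a small *cluster* of $M$ circles, any two of which cross twice and have linking number $\pm1$. Let $D$ be the resulting diagram. For an instance of size $m$, it has $c=O((k+1)^2m^2)$ crossings.

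Let $c_0$ be the sum of $2|\mathrm{lk}(X,Y)|$ over all unordered pairs of components. Every diagram of this link has at least $c_0$ crossings. In $D$, the only crossings not counted by $c_0$ are the two between the strands of the trigger. So $c=c_0+2$.

**Proposition 6.1.** *If $d<\infty$, then type III moves and one type II move take $D$ to a diagram with $c_0$ crossings. Conversely, every sequence that takes $D$ to a diagram with $c_0$ crossings using at most $k$ extra crossings has length at least $d/9$.*

The first statement follows by cabling the moves of Proposition 4.2. For the rest of this section, fix a sequence as in the second statement.

Call a component $X$ *taut* in a diagram if it has no self-crossings and crosses each other component $Y$ exactly $2|\mathrm{lk}(X,Y)|$ times. Each diagram in our sequence has at most $c_0+k+2$ crossings. Two components cross an even number of times, so at most $k+2$ components fail to be taut.

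Therefore each cluster, and each cable of size $M$, has at least four taut components. A Reidemeister move involves at most three components. So at every stage, each cluster and each such cable has a taut component that is not involved in the next move. This component is still taut afterwards.

### 6.2. Clusters as punctures

Let $\Sigma$ be the sphere with one puncture in each gap of $\partial\Omega$, at the position of its cluster.

**Lemma 6.2.** *The diagram formed by the main components changes by Reidemeister moves and isotopies in $\Sigma$.*

*Proof.* We keep one point on a taut component of each cluster. The taut components of a cluster cross one another, so their union is connected. This union is disjoint from every component outside the cluster.

Before each move, slide the point within this union to a taut component that is not involved in the move. The move then takes place in a disc that misses all our points. So the points never meet each other or the main components. After composing with an ambient isotopy of the sphere, we may regard them as fixed. $\square$

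### 6.3. Lifting to the universal cover

Give $\Sigma$ a complete hyperbolic metric of finite area. The punctured rectangle $\Omega$ lifts to an ideal polygon in the hyperbolic plane. In $D$, each main component has a *distinguished lift*, which passes through this polygon. We follow these lifts through the sequence of moves, using Lemma 6.2.

Each main component has at least two punctures on each side, so it is homotopic to a closed geodesic. Its distinguished lift therefore has two ideal endpoints, and these stay fixed throughout the sequence.

In $D$, different cables leave the polygon through different sides. So components from different cables are not homotopic, and their distinguished lifts have distinct endpoints, in the same cyclic order as the ends of the strands of $T$. Moreover, these lifts initially cross only inside the polygon, where they reproduce $T$.

A *selection* is a choice of one taut component from each of a given set of cables.

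**Lemma 6.3.** *At any stage, the distinguished lifts of a selection form a weaving in the closed disc, similar to the corresponding strands of $T$.*

*Proof.* Consider the distinguished lifts of two components from different cables, at any stage. If two of their mutual crossings projected to the same crossing, a non-trivial covering transformation would preserve both lifts. This is impossible, since their endpoints are distinct. So they cross at most as many times as the components do.

In particular, the invariants $e$ and $\mu$ are defined for distinguished lifts from different cables. Each move in $\Sigma$ lifts to a locally finite family of moves, of which only finitely many involve two such lifts. So these invariants are constant, by Lemma 2.1. Self-crossings, of which there may be infinitely many, do not affect them.

Now suppose that the components are taut. Their lifts have no self-crossings. If two of the components have linking number zero, then they are disjoint, and so are their lifts. Otherwise they cross twice, and the ends of their lifts interleave. The lifts then cross an odd number of times that is at most two, and hence exactly once. $\square$

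### 6.4. Completion of the proofs

*Proof of Proposition 6.1.* We maintain a selection from all the cables of size $M$, together with an assignment that is compatible with its distinguished lifts. By Lemma 6.3 and Corollary 4.4, this assignment is a solution of $\psi$. We start with any selection and with the standard extension of $\sigma_0$.

Before each move, we replace each selected component that is involved in the move by a taut component of the same cable that is not. The move then has no effect on the selection. There are at most three replacements, which we make one at a time. We claim that after each replacement, compatibility can be restored by a walk with at most three flips.

Replacing a copy of $a_x$ or $s_x$ does not change which occurrences are supported. Replacing a copy of $b_x$ changes only the supported occurrences of $x$. In that case, flipping $x$ if necessary gives a compatible assignment, which is a solution.

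Now suppose that a copy of $u_K$ or $v_K$ is replaced. Let $S$ and $S'$ be the sets of supported occurrences of variables before and after the replacement. They agree away from $K$. No variable appears with both signs in $S$, or in $S'$. A variable occurs at most once in $K$, so no variable appears with both signs in $S\cup S'$ either.

Flip, one at a time, those variables of $K$ whose occurrence lies in $S'$ and is currently false. Each intermediate assignment still makes every occurrence in $S$ true, so it is a solution. The last one is compatible with the new selection. This proves the claim.

We thus obtain a walk for $\psi$ with at most nine flips per move. The final diagram has $c_0$ crossings, so all of its components are taut. We may therefore add the two components of the trigger to the selection. By Lemma 6.3 and Corollary 4.4, the variable $z$ is true at the end of the walk. By Lemma 3.3, the sequence has at least $d/9$ moves. $\square$

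*Proof of Theorem 1.3.* Apply Proposition 6.1 to the counter with $N+2$ levels. It has size $O(N)$, and $9\cdot2^N\le d<\infty$. Since $d$ is finite, the crossing number of the link is $c_0$. So the diagrams with $c_0$ crossings are exactly the minimal ones. $\square$

*Proof of Theorem 1.4.* Given an instance of size $m$, take $k$ to be a fixed power of $m$. Since $c=O((k+1)^2m^2)$, we may choose this power so that $k\ge c^{1/2-\delta}$ for all large $m$. The diagram $D$ can be constructed in polynomial time. If $d<\infty$, then $D$ can be reduced to $c-2$ crossings using no extra crossings. If $d=\infty$, then it cannot be so reduced using $k$ extra crossings. Now apply Proposition 3.1. $\square$

## 7. Final remarks

### 7.1. The role of the restriction on crossings

The inequality $(*)$ is linear in the functions $g_x$. So one can pass between $T(\sigma)$ and $T(\sigma')$, for any two solutions, by interpolating these functions linearly. This is an isotopy of the tangle, but it may create extra crossings between $a_x$ and $b_x$. The difficulty in our examples comes entirely from the non-convex requirement that these strands cross only once. This explains why the method gives no lower bound for unrestricted sequences.

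The unknot diagrams of Theorem 1.1 show how abruptly the behaviour can change. With $\kappa$ extra crossings, one can straighten the beads at once and then untangle the diagram in a linear number of moves. With none, exponentially many moves are needed.

### 7.2. Further problems

Does Theorem 1.3 hold for the unknot? The proof uses linking numbers both to keep the cables taut and to keep the clusters together. For a single unknotted component, something else would have to take their place.

How many extra crossings are needed before a polynomial bound becomes available? For the unknot, quadratically many suffice by [12], and Theorem 1.1 shows that zero do not. For general links, Theorem 1.3 shows that $c^{1/2-\delta}$ do not. It would be very interesting to know whether a linear number is enough.

Finally, Koenig and Tsvietkova [11] and de Mesmay, Rieck, Sedgwick and Tancer [3] have shown that it is NP-hard to minimise the length of a sequence of Reidemeister moves. Theorem 1.4 shows that, for links, it is PSPACE-hard even to approximate the least number of extra crossings. Is the same true of the unknot?
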